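# Structure of the Donaldson invariants of families of metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a closed simply connected four-manifold with $b^+\ge1$. We compute the $SO(3)$ Donaldson invariants of all closed families of metrics on $X$ of positive dimension. They vanish unless the dimension is $b^+-1$, and are then given by modular forms. For non-spin $X$ we deduce the Moore–Witten relation between the Donaldson and Seiberg–Witten invariants of these families. Using Muñoz's ring $HF^*(\Sigma\times S^1)$, we also extend the structure theorem for Donaldson invariants to $b^+=1$.

## 1. Introduction

Let $X$ be a smooth, closed, oriented, simply connected four-manifold with $b=b^+\ge1$ and signature $\sigma$. We identify $H_2$ with $H^2$ and put $\Lambda=H^2(X;\mathbb Z)$, $H=\Lambda\otimes\mathbb R$. In $\mathbb A(X)=\mathrm{Sym}^*(H_0\oplus H_2)$, surfaces have degree 1 and the class $x$ of a point has degree 2. Fix a homology orientation and $w\in\Lambda\setminus2\Lambda$. A family $g$ of metrics, parametrised by a closed oriented $m$-manifold, has the following invariants.

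- **Linking numbers.** The period map $\Pi:\mathrm{Met}\to\mathrm{Gr}$ sends a metric to its self-dual harmonic forms, a point of the contractible space of positive $b$-planes in $H$. For $\xi\in\Lambda$, the projection $\xi^+$ is a section of the tautological bundle. If $\xi^2<0$, it vanishes transversally along a contractible *wall* $W_\xi$ of codimension $b$. When $m=b-1$ and $\xi^+\ne0$ along the family, $\mathrm{lk}(g,\xi)$ is the degree of $\xi^+/|\xi^+|$.

- **Donaldson invariants.** $D^w(g;z)$ is the evaluation of $z\in\mathbb A(X)$ on the parametrised moduli space of anti-self-dual $SO(3)$-connections with $w_2=w$. These invariants were proposed by Donaldson [D2] and studied for $m=1$ by Ruberman [R].

- **Seiberg–Witten invariants.** For $m=b-1$ and a characteristic class $K\neq0$ with $K^2\ge\sigma+8$, $SW(g,K)$ is the analogous count of monopoles, with small perturbation. Li and Liu [LL] proved that, with suitable sign conventions, $SW(g,K)=\mathrm{lk}(g,K)$. (If $b=1$, the family here is a difference of two metrics.)

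The Donaldson invariants are harder to compute, because a reducible connection can carry any number of bubbles. For $b=1$, Kotschick and Morgan [KoM] conjectured that the jump across a wall is a homotopy invariant. Assuming this, Göttsche [G] found the jump in closed form, and Moore and Witten [MW] explained his formula by an integral over the $u$-plane. Algebraic surfaces are treated in [GNY]. Chen [C] and, subject to a gluing hypothesis, Feehan and Leness [FL] gave arguments for the conjecture by describing the ends of the moduli space. For $b\ge2$ we know of no formula that takes bubbles into account.

In this paper we prove three results.

1. For every $b$ and every $m\ge1$, $D^w(g;z)$ vanishes unless $m=b-1$. In that case it is an explicit sum over the walls, weighted by linking numbers (theorem 8). The argument also covers the jumps for $b=1$, where it recovers Göttsche's formula.

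2. For non-spin $X$, this invariant equals a $u$-plane integral plus an explicit combination of the $SW(g,K)$ (theorem 10).

3. For $b=1$, the invariants of $X$ in any chamber are those of a rational surface plus a finite sum over basic classes (theorem 13). For $b>1$ the structure theorem is due to Kronheimer and Mrowka [KrM] for simple type, and to Muñoz [M2], [M3] in general. The case $b=1$ is the application of the ring $HF^*(\Sigma\times S^1)$ singled out in the introduction of [M1].

We never describe a neighbourhood of a reducible connection with bubbles. A lifting property of $\Pi$ (theorem 2) shows that the contribution of a wall is a diffeomorphism invariant. Connected sum with $S^2\times S^2$ raises $b$ and $m$ by one and preserves the invariant. After enough such sums, Wall's theorems provide all the diffeomorphisms we need.

We do not treat non-trivial bundles of four-manifolds. Nor do we identify the basic classes of theorem 13 with Seiberg–Witten classes (see section 7).

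*Acknowledgements.* Proposition 4(c) is a version of Ruberman's gluing argument [R, lemma 3.2]; see [BK] for monopoles. The way the recursions of section 4 are solved for $b=1$ is Göttsche's. The use of three cusps in section 5 follows [MW] and [GZ]. Lemma 1 is a Riemannian analogue of the symplectic inflation of Lalonde and McDuff. Scaduto [S] proved earlier that $\Pi$ has dense image, and is onto when $b=1$.

## 2. Structure of the period map

For $P\in\mathrm{Gr}$ put $|v|_P^2=(v^+)^2-(v^-)^2$. This positive form determines $P$. If $P=\Pi(g)$, it is the minimum of $\int|a|_g^2$ over closed forms $a$ in the class $v$. All these forms have determinant 1 on $\Lambda$. So, for an invariant metric on $\mathrm{Gr}$,
$$|v|^2_{P'}\le(1+\varepsilon)|v|_P^2\ \text{ for all }v\quad\Longrightarrow\quad \mathrm{dist}(P,P')\le C\varepsilon.\tag{1}$$

Let $0\ne F\in\Lambda$ with $F^2=0$. For $t\ge0$ define $\phi_F^t:\mathrm{Gr}\to\mathrm{Gr}$ by
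$$|v|^2_{\phi^t_F(P)}=\min_{c\in\mathbb R}\big(|v-tcF|_P^2+tc^2\big)+t(v\cdot F)^2.\tag{2}$$
This is again the norm of a point of $\mathrm{Gr}$. Indeed, $F^\pm$ span a hyperbolic plane, and on its complement the norm is unchanged. The two null lines of the plane stay orthogonal for the norm, and their squared norms are multiplied by $(1+t|F|_P^2)^{\mp1}$. The derivative of (2) at $t=0$ is $4(v\cdot F^+)(v\cdot F^-)$. We call this vector field $V_F$.

**Lemma 1.** *Let $\mathcal C\subset\mathrm{Met}$ be compact and $t_0,\varepsilon>0$. There is a continuous map $\mathcal C\times[0,t_0]\to\mathrm{Met}$, $(g,t)\mapsto g_t$, with $g_0=g$ and $\mathrm{dist}(\Pi(g_t),\phi_F^t\Pi(g))<\varepsilon$.*

*Proof.* Represent $F$ by a connected surface $\Sigma$ with neighbourhood $\Sigma\times D^2$. Let $y$ be the coordinate on $D^2$ and $A$ the $g$-area of $\Sigma$. Take a bump function $\rho\ge0$ of integral 1, put $\rho_r(y)=r^{-2}\rho(y/r)$, and set
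$$g_t=g+\kappa|dy|^2,\qquad\kappa=tA\rho_r .$$
By (1), it suffices to bound the $g_t$-norm of each unit vector $v$ by (2), up to a small error. All estimates below are uniform in $g,t,v$.

Let $c$ realise the minimum in (2), and let $a$ be the $g$-harmonic form in the class $v-tcF$. Then $(v\cdot F)\mathrm{vol}_\Sigma/A-a|_\Sigma=d\gamma$, with $\gamma$ uniformly bounded in each $C^k$. In the plane there are cut-off functions $\chi(y)$, equal to 1 near 0, of arbitrarily small $L^2_1$ norm. Fix one so that $a'=a+d(\chi\gamma)$ is as close to $a$ in $L^2$ as we need. We test with the closed form
$$\beta=a'+tc\rho_r\,dy_1\wedge dy_2,\qquad[\beta]=v.$$

Split the tangent space into $T=\ker dy$ and its $g$-orthogonal complement $N$. This splitting is also $g_t$-orthogonal. The two eigenvalues of $g_t|_N$ relative to $|dy|^2$, and their geometric mean $J$, lie in $[\kappa+C^{-1},\kappa+C]$. So the mixed components of $\beta$ have bounded energy density, and
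$$|\beta|^2_{g_t}\,d\mathrm{vol}_{g_t}=\big(\beta_T^2J+\beta_N^2/J+O(1)\big)\,\mathrm{vol}_T\,dy_1dy_2,$$
where $\beta_T,\beta_N$ are the coefficients of $\mathrm{vol}_T$ and $dy_1\wedge dy_2$.

On the support of $\rho_r$ we have $\beta_T=(v\cdot F)/A+O(r)$ and $\beta_N=c\kappa/A+O(1)$. Also $\int\kappa\,\mathrm{vol}_T\,dy_1dy_2=tA^2+O(r)$. Hence this support contributes at most $t(v\cdot F)^2+tc^2+O(r)$. Elsewhere $\beta=a'$ and $g_t=g$. Now take $r$ small. ∎

**Theorem 2.** *Let $(Y,Y')$ be a compact polyhedral pair. Let $\psi:Y\to\mathrm{Gr}$ and $g:Y'\to\mathrm{Met}$ be continuous, with $\Pi g=\psi|_{Y'}$. Then $g$ extends to $Y$ with $\Pi g$ arbitrarily close to $\psi$. Consequently $\Pi^{-1}(U)\to U$ is a weak homotopy equivalence for every open $U\subset\mathrm{Gr}$.*

*Proof.* Extend $g$ to $Y$ using the convexity of $\mathrm{Met}$. We may assume that $\Lambda$ is indefinite. Let $\psi_s(k)$, $0\le s\le1$, be the geodesic from $\Pi g(k)$ to $\psi(k)$.

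The tangent space at $P$ is spanned by the forms $(v\cdot e)(v\cdot e')$, for unit vectors $e\in P$, $e'\in P^\perp$. The real null vectors $e\pm e'$ produce these forms with both signs. An indefinite unimodular lattice has a null vector, so rational null lines are dense among real ones. Hence finitely many fields $V_{F_i}$ span, with non-negative coefficients, every tangent space along the compact image of the homotopy.

By a partition of unity there is a continuous relation among the $V_{F_i}$ with positive coefficients. Express $\partial_s\psi_s$ in the $V_{F_i}$ by a continuous linear rule, and add $C|\partial_s\psi_s|$ times this relation. For large $C$ we get
$$\partial_s\psi_s(k)=\sum_i a_i(k,s)V_{F_i},$$
with $a_i\ge0$ continuous and zero for $k\in Y'$.

Starting from $\Pi g(k)$, apply in turn the maps $\phi_{F_i}^{a_i(k,j/n)/n}$, for all $i$, for $j=0,\dots,n-1$. This is an Euler scheme, and it converges uniformly to $\psi(k)$. Fix a large $n$ and realise the finitely many steps successively by lemma 1. The metrics over $Y'$ do not change.

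The last assertion follows by taking $Y$ to be a disc and $Y'$ its boundary. ∎

## 3. Invariants of families

For $p\equiv w^2\pmod 4$, the moduli space with $w_2=w$ and $p_1=p$ has dimension $-2p-3(1+b)$. A class $\xi$ has *type* $(w,p)$ if $\xi\equiv w\pmod2$ and $p\le\xi^2<0$. The walls of this type are locally finite. There are no flat connections, so the Uhlenbeck compactification contains reducibles exactly over these walls. A family that misses them is *admissible*.

We use the usual representatives $V(z)$ of monomials $z\in\mathbb A(X)$, and the following standard facts [DK, §§4.3, 4.4, 9.2].

**(C)** For a generic compact family, the irreducible solutions form manifolds of the expected dimension, cut transversally by the representatives. If a cut-down space has dimension at most 3, its Uhlenbeck closure adds only points whose underlying connection is reducible.

The second statement holds because a bubble lowers the dimension by 8 and releases conditions of codimension at most 4.

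For an admissible closed $m$-dimensional family, and $z$ of degree $d$ with $2d=-2p-3(1+b)+m$, the invariant $D^w(g;z)$ counts the solutions in $V(z)$. Changing the lift $w$ to $\xi$ multiplies it by
$$\epsilon(\xi,w)=(-1)^{((\xi-w)/2)^2}.$$

If $m\ge1$, a constant generic family has an empty cut-down space, and any family is homotopic to it in $\mathrm{Met}$. So nothing is lost by the following convention.

*From now on a family is a map $g:Y\to\mathrm{Met}$, with $Y$ compact and oriented of dimension $m+1\ge1$, admissible on $\partial Y$. Its invariants are those of $g|_{\partial Y}$.*

When $\dim Y=b$, we have $d=-p-b-2$, and $\mathrm{lk}(g,\xi)$ counts the zeros of $\xi^+$ on $Y$. Identities between generating series are read degree by degree.

**Proposition 3.** *If $\dim Y\ne b$, then $D^w(g;z)=0$. If $\dim Y=b$, then*
$$D^w(g;z)=\tfrac12\sum_{\xi\text{ of type }(w,p)}\epsilon(\xi,w)\,\mathrm{lk}(g,\xi)\,\delta_{X,\xi}(z).$$
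*The linear functions $\delta_{X,\xi}$ are independent of $g$, $w$ and the homology orientation, and are natural under orientation-preserving diffeomorphisms.*

*Proof.* Let $\overline M$ be the compactified moduli space over $Y$, and $Z$ the oriented 1-manifold of irreducible solutions in $V(z)$. The ideal connections that reduce with class $\pm\xi$ form a compact set $R_\xi\subset\overline M$. These sets are disjoint and finite in number.

Choose a continuous function $\rho_\xi:\overline M\to[0,1]$ that is 0 near $R_\xi$, and 1 near the other reducibles and over $\partial Y$. We may take it smooth on $Z$, with regular value $1/2$. By (C), the set $Z\cap\rho_\xi^{-1}(1/2)$ is finite. Call its signed count $n_\xi(g;z)$. If the sets $\{\rho_\xi<1\}$ are chosen disjoint, the compact 1-manifold $Z\cap\bigcap\{\rho_\xi\ge1/2\}$ shows that
$$D^w(g;z)=\sum_{\pm\xi}n_\xi(g;z).$$

The definition of $n_\xi$ only requires that $\partial Y$ miss the single wall $W_\xi$. The same construction applies to a bordism of such families, where the level set is a compact 1-manifold. So $n_\xi$ is independent of $\rho_\xi$ and of the representatives of $x$, and is a bordism invariant. If we omit one surface class $\alpha$ from $z$, the level set is a closed surface by (C), and $n_\xi$ is the value of $\mu(\alpha)$ on it. Hence $n_\xi$ is linear in $z$ and independent of all the representatives.

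Thus $n_\xi(\,\cdot\,;z)$ is a homomorphism on the oriented bordism group
$$\Omega_{m+1}(\mathrm{Met},\mathrm{Met}\setminus\Pi^{-1}W_\xi)\cong\Omega_{m+1}(\mathrm{Gr},\mathrm{Gr}\setminus W_\xi)\cong\Omega_{m+1-b}(\mathrm{pt}).$$
The first isomorphism comes from theorem 2 and the second is the Thom isomorphism.

The group is zero if $m+1-b$ is negative or equal to 1. If $m+1-b\ge2$, it is generated by families over $D^b\times Y_0$ pulled back from a generic family over $D^b$. Their cut-down spaces are empty for dimension reasons, so $n_\xi=0$.

If $m+1=b$, the group is $\mathbb Z$, detected by $\mathrm{lk}(g,\xi)$. Define $\delta_{X,\xi}(z)$ as the value on the generator, computed with the lift $w=\xi$. Reversing the homology orientation changes the sign of both $n_\xi$ and $\mathrm{lk}$. Naturality follows. ∎

Now let $\dim Y=b$. We consider three choices of a manifold $N$, a class $v\in H^2(N;\mathbb Z)$, an element $z_N\in\mathbb A(N)$ and metrics $h$ on $N$ parametrised by $J$.

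- **(a)** $N=\overline{\mathbb{CP}}{}^2$, $v=0$, $z_N=1$. Here $J$ is a point and $h$ is the Fubini–Study metric.
- **(b)** The same, with $v=z_N=E$, the exceptional class.
- **(c)** $N=S^2\times S^2$ with factors $A,A'$, and $v=A-A'$, $z_N=A$. Here $J=[-R,R]$, and $h_s$ is a product of round metrics with area ratio $e^s$.

An anti-self-dual connection on $N$ with $w_2=v$ has $p_1\le v^2$. *Equality holds only for the reducible of class $v$ (at $s=0$ in case (c)), and its deformation complex has $H^1=0$ and $H^2=H^+(N)$.*

In (a) and (b) this follows from the index formula, since $H^2$ always vanishes for an anti-self-dual metric of positive scalar curvature. In (c), an irreducible solution with $p_1=-2$ would be a stable bundle $\mathcal V$ with $\chi(\mathrm{End}\,\mathcal V)=4+p_1=2$. But stability gives $h^0=1$ and $h^2=0$, a contradiction. The claim about the reducible holds because $\mathcal O(1,-1)$ and its dual are acyclic.

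In case (c), *for large $R$ there are no solutions with $p_1\ge p-2$ and $|s|\ge R$.* Indeed $w_2$ is non-zero on both factors, so the Yang–Mills energy on each small sphere has a positive lower bound. Integrating over the other factor gives total energy at least $ce^{|s|}$. We fix such an $R$.

For $\eta=kA+lA'$ with $k,l$ odd and $\eta^2\ge p-2$, we can orient $J$ so that $\mathrm{lk}(h,\eta)=\mathrm{sgn}\,k$ if $kl<0$. It is zero if $kl>0$. In cases (a) and (b) put $\mathrm{lk}(h,\eta)=1$.

**Proposition 4.** *For a small neck, the family $g\#h$ on $X\#N$ over $Y\times J$ is admissible for $(w+v,p+v^2)$. For classes of this type,*
$$\mathrm{lk}(g\#h,\xi+\eta)=\mathrm{lk}(g,\xi)\,\mathrm{lk}(h,\eta),$$
*understood as zero unless $\xi$ has type $(w,p)$. Moreover*
$$D^{w+v}(g\#h;z\,z_N)=\pm D^w(g;z).$$
*The sign is $+$ in (a) and (b), and depends only on $b$ in (c).*

*Proof.* We form the sums in normal coordinates at fixed points. A harmonic form can be made to vanish near such a point by adding an $L^2$-small exact form. So by (1), $\Pi(g\#h)$ tends uniformly to $\Pi(g)\oplus\Pi(h)$ as the neck shrinks.

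Suppose that $\xi+\eta$, of type $(w+v,p+v^2)$, is orthogonal to such a plane. Then $\xi^2<0$ and $\eta^2\le v^2$. Hence $\xi$ has type $(w,p)$, which is impossible over $\partial Y\times J$. Also $\eta^2>p+v^2$, which is impossible over $Y\times\partial J$. This proves admissibility. The linking number counts the zeros of the product section $(\xi^+,\eta^+)$, which gives its formula.

Take $g$ generic on $\partial Y$. Let the neck shrink, and consider solutions, possibly ideal, in the closure of $V(z)$ over $\partial(Y\times J)$. A subsequence converges, with $\ell$ bubbles, to solutions $A_X$ and $A_N$ with
$$p_1(A_X)+p_1(A_N)\ge p+v^2+4\ell$$
[DK, §7.3]. The existence of $A_N$ excludes $Y\times\partial J$. So the limit lies over $\partial Y$, and $A_X$ is irreducible. Since $p_1(A_N)\le v^2$, the count in (C) forces $p_1(A_X)=p$, $p_1(A_N)=v^2$ and $\ell=0$. Thus $A_X$ is one of the points counted by $D^w(g;z)$, and $A_N$ is the reducible described above.

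Both solutions are unobstructed once the parameters are included. For $A_X$ this is genericity. For $A_N$ in case (c), the derivative of $v^+$ in $s$ spans $H^2=H^+(N)$. The gluing theorem [DK, §§7.2, 7.3], with parameters as in [R], now describes all solutions in $V(z)$. They are regular, and form one copy of $SO(3)/\mathrm{Stab}(A_N)$ for each $A_X$.

In (a) this copy is a point. In (b) and (c) it is a 2-sphere. On its product with $N$ minus a ball, the universal bundle reduces with first Chern class $v+t$, where $t$ has degree $\pm2$ on the sphere. Therefore $\mu(z_N)=-\frac14(v+t)^2/z_N$ has degree $\pm v\cdot z_N=\pm1$.

Orientations are compared by excision, so the sign is the same for every $A_X$ and depends at most on $b$. In (a) and (b) the parameter space and $H^+$ are unchanged, and the sign is that of the usual blow-up formulas, namely $+$ [FS, lemma 2.3]. ∎

## 4. A formula for $D^w(g)$

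Put $q=e^{\pi i\tau}$, and let a dot denote $q\,d/dq$. Define
$$\theta_2=\sum_{n\in\mathbb Z} q^{(n+\frac12)^2},\qquad\theta_3=\sum_{n\in\mathbb Z} q^{n^2},\qquad\theta_4=\sum_{n\in\mathbb Z}(-1)^nq^{n^2},$$
$$f=\frac{\theta_2\theta_3}2=q^{1/4}+\cdots,\qquad T=\frac{\dot\theta_4}{2\theta_4f^2},\qquad u=-\frac{\theta_2^4+\theta_3^4}{4f^2}=-\tfrac14q^{-1/2}-5q^{1/2}+\cdots.$$
We need three classical identities:
$$f\theta_4=\sum_{n\ge0}(-1)^n(2n+1)q^{(n+\frac12)^2},\qquad f^2=\sum_{k,l>0\text{ odd}}l\,q^{kl/2},\qquad u=6T-\frac{(f\theta_4)^{\boldsymbol\cdot}}{f^3\theta_4}.\tag{3}$$

Until theorem 8, assume that $\Lambda$ is odd with $b^-\ge2$, and that $\dim Y=b$. Give variables $L,Q,\lambda$ the weights $1,2,2$. We look for series $G_n(L,Q,\lambda)$, $n<0$, such that for all $w$ and $g$
$$D^w(g;e^{\alpha+\lambda x})=\tfrac12\sum_{\xi\equiv w,\ \xi^2<0}\epsilon(\xi,w)\,\mathrm{lk}(g,\xi)\,G_{\xi^2}(\xi\cdot\alpha,\alpha^2,\lambda).\tag{4}$$
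We require the weight $d$ part of $G_n$ to vanish unless $n+d+b+2\in4\mathbb Z_{\ge0}$. The terms for $\xi$ and $-\xi$ are then equal.

**Lemma 5.** *If the right side of (4) vanishes in weight $d$ for all $w$ and $g$, then every $G_n$ vanishes in weight $d$.*

*Proof.* Otherwise take the least $n$ for which this fails. There are orthogonal classes $h,e_1,e_2$ of squares $1,-1,-1$. For a suitable $j\ge0$, one of $jh+(j+1)e_1$ and $jh+(j+1)e_1+e_2$ is a primitive class $\xi$ of square $n$.

Take $w=\xi$. By theorem 2, choose $g$ with periods close to a small disc transverse to $W_\xi$ at a generic point. Only multiples of $\xi$ then contribute, and by the minimality of $n$ only $\pm\xi$. The functions $\xi\cdot\alpha$ and $\alpha^2$ are algebraically independent, so $G_n=0$ in weight $d$. ∎

**Proposition 6.** *Series $G_n$ satisfying (4) exist, and depend only on $b$ and $\sigma$.*

*Proof.* Let $X_k=X\#k(S^2\times S^2)$. We use three theorems of Wall [W1], [W2], [W3].

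- If $b^\pm\ge2$, the isometries of a unimodular lattice are transitive on the primitive non-characteristic vectors of a given square.
- If $\Lambda$ is indefinite and $k\ge1$, every isometry of $H^2(X_k;\mathbb Z)$ comes from a diffeomorphism.
- If $X$ and $X'$ have isomorphic forms, then $X_k\cong X'_k$ for large $k$.

Fix $d$, hence $p$, and take $k\ge|p|\ge3$. Apply proposition 4(c) $k$ times and then proposition 3. The form of $S^2\times S^2$ is even, so $\epsilon(\eta,v)=1$. We get
$$D^w(g;z)=\pm\tfrac12\sum_\xi\epsilon(\xi,w)\,\mathrm{lk}(g,\xi)\sum_{\eta_1,\dots,\eta_k}\Big(\prod_i\mathrm{lk}(h,\eta_i)\Big)\,\delta_{X_k,\zeta}(zA_1\cdots A_k),$$
where $\zeta=\xi+\sum\eta_i$ and $\zeta^2\ge p-2k$.

Some $\eta_i$ equals $\pm(A_i-A_i')$, since otherwise $\zeta^2<-6k<p-2k$. So $\zeta$ is primitive. It is not characteristic, since $\zeta\cdot A_1$ is odd.

By naturality, each homogeneous part of $\delta_{X_k,\zeta}(e^{\beta+\lambda x})$ is invariant under the integral isometries fixing $\zeta$. These contain an arithmetic subgroup of $SO(\zeta^\perp)$, where $\zeta^\perp$ is indefinite of rank at least 5. Such a subgroup is Zariski dense [Bo]. So each homogeneous part is a polynomial in $L=\zeta\cdot\beta$, $Q=\beta^2$ and $\lambda$. By transitivity, this polynomial depends only on $\zeta^2$ and on the diffeomorphism type of $X_k$.

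The $A_i$ span an isotropic space orthogonal to $H$. So inserting $A_i$ amounts to applying $(\eta_i\cdot A_i)\partial_L$. This gives (4) in weight $d$. By lemma 5 the result is independent of $k$. Taking $k$ large shows that it depends only on the lattice, hence only on $b$ and $\sigma$. ∎

Put $\mathbf G_{b,\sigma}=\sum_{n<0}G_nq^{n/4}$. This is a series in $L,Q,\lambda$ whose coefficients are polar parts, that is, elements of $\mathbb C((q^{1/4}))/\mathbb C[[q^{1/4}]]$.

**Lemma 7.** *We have*
$$\mathbf G_{b,\sigma}=\theta_4\,\mathbf G_{b,\sigma-1}=-2f\theta_4\,\partial_L\mathbf G_{b,\sigma-1}=\pm2f^2\,\partial_L\mathbf G_{b+1,\sigma},\tag{5}$$
*with a sign depending only on $b$. For $b=1$ we also have*
$$(4\dot\theta_4\,\partial_L^2-2\theta_4\,\partial_Q)\mathbf G_{1,\sigma-1}=0,\qquad\partial_\lambda\mathbf G_{1,\sigma}=\big(8(f\theta_4)^{\boldsymbol\cdot}\,\partial_L^3-12f\theta_4\,\partial_L\partial_Q\big)\mathbf G_{1,\sigma-1}.\tag{6}$$

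*Proof.* Expand both sides of proposition 4 by (4), and compare them using lemma 5.

On the blow-up, the class $\xi+jE$ has square $\xi^2-j^2$. For $j=2n$ or $2n+1$ it carries the extra sign $(-1)^n$. Replacing $\alpha$ by $\alpha+tE$ replaces $(L,Q)$ by $(L-jt,Q-t^2)$. So inserting $E$, $E^2$, $E^3$ acts as
$$-j\partial_L,\qquad j^2\partial_L^2-2\partial_Q,\qquad-j^3\partial_L^3+6j\,\partial_L\partial_Q .$$
Summing over $j$ with weight $q^{j^2/4}$ and using (3), cases (a) and (b) give the first two equalities in (5). Case (c) gives the third, because
$$\sum_\eta\mathrm{lk}(h,\eta)\,(\eta\cdot A)\,q^{-\eta^2/4}=-2f^2.\tag{7}$$

For $b=1$ there are also the blow-up formulas $D^w(g\#h;E^2z)=0$ and $D^{w+E}(g\#h;E^3z)=-D^w(g;xz)$ [G, theorem 2.6]. They give (6) in the same way. ∎

**Theorem 8.** *Let $X$ be any closed simply connected four-manifold with $b\ge1$, and let $g:Y\to\mathrm{Met}$ be a family. If $\dim Y\ne b$, its invariants vanish. If $\dim Y=b$, then*
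$$D^w(g;z)=\frac{\varepsilon_b}2\sum_{\xi\equiv w,\ \xi^2<0}\epsilon(\xi,w)\,\mathrm{lk}(g,\xi)\,\delta_\xi(z),$$
*where*
$$\delta_\xi(e^{\alpha+\lambda x})=\operatorname*{Coeff}_{q^0}\left[8\dot u\,\frac{\theta_4^{\sigma}}{f^{b}}\,q^{-\xi^2/4}\exp\Big(-\frac{\xi\cdot\alpha}{2f}+T\alpha^2+u\lambda\Big)\right].$$
*The sign $\varepsilon_b$ depends only on $b$ and on the orientation conventions.*

*Proof.* The vanishing is proposition 3.

Write $\mathbf G_{b,\sigma}=\sum_j\mathbf G^{(j)}L^j/j!$. By (5), $\mathbf G^{(j)}=-2f\,\mathbf G^{(j+1)}$. Lift the coefficients of each $\mathbf G^{(j)}$ to Laurent series. Then $(-2f)^j\mathbf G^{(j)}$ converges $q$-adically. Its limit $M_{b,\sigma}(Q,\lambda)$ is the unique series such that $\mathbf G_{b,\sigma}$ is the polar part of $e^{-L/2f}M_{b,\sigma}$.

By this uniqueness, (5) and (6) become exact identities for $M$, with $\partial_L$ replaced by $-1/2f$. Using (3), they read
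$$M_{b,\sigma}=\theta_4M_{b,\sigma-1}=\pm fM_{b+1,\sigma},\qquad\partial_QM_{1,\sigma}=TM_{1,\sigma},\qquad\partial_\lambda M_{1,\sigma}=uM_{1,\sigma}.$$
Hence
$$M_{b,\sigma}=\pm\,c(q)\,\theta_4^\sigma f^{-b}e^{TQ+u\lambda}$$
for a single series $c(q)$. The condition on weights gives $c\in q^{-1/2}\mathbb C[[q]]$.

Formula (4) with this $M$ holds for every $X$. To see this, blow up twice using proposition 4(a). The sums over even multiples of the two exceptional classes contribute $\theta_4^2$.

It remains to find $c$. Its leading coefficient is the jump of the degree zero invariant for $b=1$ across a wall with $\xi^2=p=-3$. No bubbles occur there, and the jump is $\pm1$ [K].

Next apply the formula to $X=S^2\times S^2$ with the family $h$, whose ends have empty moduli spaces. Taking $z=Ax^r$ and using (7), we find that $c\,u^r$ has no constant term, for every $r\ge0$. The same holds for $\dot u\,u^r$, which is a derivative.

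For the appropriate sign, $c\mp8\dot u$ lies in $q^{1/2}\mathbb C[[q]]$. If it had a leading term of order $q^{r/2}$, its product with $u^r$ would have a non-zero constant term. Therefore $c=\pm8\dot u$. ∎

**Example 9.** Put $\ell=-\xi\cdot\alpha/2$. In the lowest degree, $d=-\xi^2-b-2$, we get $\delta_\xi(\alpha^{d-2r}x^r)=(-\frac14)^r\ell^{\,d-2r}$. In the next degree, $d=-\xi^2-b+2$, one bubble occurs and
$$\delta_\xi(\alpha^d)=-d(d-1)\,\alpha^2\,\ell^{\,d-2}-2(d+b+\sigma+10)\,\ell^{\,d}.$$
By theorem 2 every wall is linked by some family. So every indefinite $X$ has non-zero family invariants, even when its ordinary Donaldson invariants vanish.

## 5. Seiberg–Witten decomposition of $D^w(g)$

Assume that $X$ is not spin, that $\dim Y=b$, and that the periods of $\partial Y$ lie on no wall. The last condition holds for generic families.

For $v\in H$, let $\Psi(v)$ be the pull-back by $v^+$ of the Mathai–Quillen Thom form of the tautological bundle. We scale it to be a polynomial in $v$ times $e^{-2\pi(v^+)^2}$. This closed $b$-form on $\mathrm{Gr}$ is the Kudla–Millson form [KuM], [Br]. Put
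$$\mathcal E(v)=\int_Y(\Pi g)^*\Psi(v).$$
By Stokes' theorem, all derivatives of $\mathcal E$ are integrals over $\partial Y$. With $y=\mathrm{Im}\,\tau$, define formal series in $\zeta\in H\otimes\mathbb C$ by
$$e_\xi=\mathcal E\Big(\frac{\sqrt y\,\xi}2+\frac{\zeta}{2i\sqrt y}\Big)q^{-\xi^2/4}e^{-\pi i\,\xi\cdot\zeta},\qquad\Theta=\sum_{\xi\equiv w}\epsilon(\xi,w)\,e_\xi,\qquad\Theta_D=\sum_{K\text{ char.}}i^{K\cdot w}e_K .$$

Kudla and Millson show that $\Psi(v)e^{\pi v^2}$ is a vector of weight $b_2/2$ in the Weil representation. Poisson summation then gives
$$\Theta(-1/\tau,\zeta/\tau)=i^b(-i\tau)^{b_2/2}e^{-\pi i\zeta^2/\tau}\,\Theta_D(\tau,\zeta).\tag{8}$$
(The usual formula has $\mathrm{Im}\,\zeta$ in place of $\zeta/2i$. Expand it in $\zeta,\bar\zeta$ and put $\bar\zeta=0$.) Set
$$\mathcal F(\tau)=\theta_4^\sigma f^{-b}e^{T\alpha^2+u\lambda}\,\Theta\Big(\tau,\frac{\alpha}{2\pi if}\Big).$$

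We shall see that $\mathcal F$ is a function of $u\in\mathbb C\setminus\{\pm2\}$. Define the *$u$-plane integral*
$$\Phi=\frac i\pi\int_{\mathbb C}d\mathcal F\wedge du,$$
cutting off the three cusps along horocycles and passing to the limit. The integrand involves only derivatives of $\mathcal E$. So $\Phi$ is an integral over $\mathbb C\times\partial Y$ of a form built from the periods. For $b=1$ this is the construction of [MW].

Finally put
$$f_D=\frac{\theta_3\theta_4}2,\qquad T_D=-\frac{\dot\theta_2}{2\theta_2f_D^2},\qquad u_D=-\frac{\theta_3^4+\theta_4^4}{4f_D^2}=-2-64q^2+\cdots,$$
$$\gamma_K(\alpha,\lambda)=\operatorname*{Coeff}_{q^0}\left[\dot u_D\frac{\theta_2^\sigma}{f_D^{b}}\,q^{-K^2/4}\exp\Big(-\frac{iK\cdot\alpha}{2f_D}+T_D\alpha^2+u_D\lambda\Big)\right].$$
This vanishes unless $K^2\ge\sigma+8$, which is the range in which $SW(g,K)$ is defined.

**Theorem 10.** *Let $d_0=-w^2-b-2$ and $\mathcal S(\alpha,\lambda)=-i^b\sum_Ki^{K\cdot w}\,SW(g,K)\,\gamma_K(\alpha,\lambda)$. Then*
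$$\varepsilon_b\,D^w(g;e^{\alpha+\lambda x})=\Phi+\mathcal S(\alpha,\lambda)+i^{d_0}\mathcal S(-i\alpha,-\lambda).$$

*Proof.* Under $\tau\mapsto-1/\tau$, the functions $\theta_4$, $f$, $u$ and $T$ become
$$(-i\tau)^{1/2}\theta_2,\qquad-i\tau f_D,\qquad u_D,\qquad T_D-\frac1{4\pi i\tau f_D^2}.$$
The last correction cancels the exponential factor in (8). The weights cancel too, since $\sigma/2-b+b_2/2=0$. Therefore
$$\mathcal F(-1/\tau)=i^b\,\theta_2^\sigma f_D^{-b}e^{T_D\alpha^2+u_D\lambda}\,\Theta_D\Big(\tau,\frac\alpha{2\pi f_D}\Big).\tag{9}$$

As $K^2\equiv\sigma\pmod8$, the right side is invariant under $\tau\mapsto\tau+1$. Also $\mathcal F(\tau+4)=\mathcal F(\tau)$, as one sees by replacing $\xi$ by $-\xi$ and using $\mathcal E(-v)=(-1)^b\mathcal E(v)$. So $\mathcal F$ is invariant under $\Gamma^0(4)$. The function $u$ identifies the quotient of the upper half plane by this group with $\mathbb C\setminus\{\pm2\}$.

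Integrating $\mathcal F\,du$ along a horocycle selects the terms of total exponent zero in $q$. For $\xi\ne0$, as $y\to\infty$, $\mathcal E(\sqrt y\,\xi/2)$ tends to $\mathrm{lk}(g,\xi)$ and the derivatives of $\mathcal E$ tend to zero. The errors are bounded by a polynomial times $\exp(-\frac\pi2y\min_{\partial Y}(\xi^+)^2)$.

In a fixed degree, the classes that occur have $\xi^2$ bounded below, so $(\xi^+)^2$ grows like a positive definite form. The Fourier coefficients multiplying them grow subexponentially in $\xi^2$. We may therefore pass to the limit term by term. The zero class does not occur, because $w\notin2\Lambda$ and $X$ is not spin.

Call the limiting residues $r_\infty$, $r_{-2}$ and $r_2$.

- At $u=\infty$ the local coordinate is $q^{1/2}$, and theorem 8 gives $2r_\infty=\varepsilon_bD^w(g;e^{\alpha+\lambda x})$.
- At $u=-2$ the local coordinate is $q^2$ in (9). Since $\mathrm{lk}(g,K)=SW(g,K)$, we get $2r_{-2}=-\mathcal S(\alpha,\lambda)$.
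- The substitution $\tau\mapsto\tau+2$ sends $(f,T,u)$ to $(if,-T,-u)$ and multiplies $q^{-\xi^2/4}$ by $i^{-w^2}$. So $r_2(\alpha,\lambda)=i^{d_0}r_{-2}(-i\alpha,-\lambda)$.

By Stokes' theorem, the limit defining $\Phi$ exists and equals $2(r_\infty+r_{-2}+r_2)$. ∎

When $K^2=\sigma+8$ we have $\gamma_K=-2^{\sigma+b+7}e^{-iK\cdot\alpha-\alpha^2/2-2\lambda}$. For $b=1$ the exponent of 2 is $1+(7\chi+11\sigma)/4$, as in Witten's conjecture.

## 6. Basic classes for $b^+=1$

Let $b=1$. By theorem 8, the invariant $D^w_{X,\omega}$ of a single metric depends only on the chamber of its period point $\omega$, normalised by $\omega^2=1$. For $w\in2\Lambda$ it is defined as usual by $D_X^w(z)=D^{w+E}_{X\#\overline{\mathbb{CP}}{}^2}(Ez)$.

Let $X'$ be another simply connected four-manifold, and fix an isometry $H^2(X')\cong H^2(X)$ respecting homology orientations. By theorem 8,
$$\Delta^w=D^w_{X,\omega}-D^w_{X',\omega}$$
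is independent of $\omega$. We can always take $X'$ to be a rational surface, using [D1] if $X$ is spin. Its invariants are known explicitly [G], [GZ].

Suppose that $0\ne\Sigma\in\Lambda$ has $\Sigma^2=0$ and $w\cdot\Sigma$ odd. If $\xi$ has type $(w,p)$ and $\xi\cdot\omega=0$, the Cauchy–Schwarz inequality in $\omega^\perp$ gives $1\le|\xi\cdot\Sigma|\le|p|^{1/2}|\omega\cdot\Sigma|$. So the horoball $|\omega\cdot\Sigma|<|p|^{-1/2}$ lies in one chamber. It contains the periods of metrics with a long neck around any surface representing $\Sigma$. Write $D^w_{X,\Sigma}$ for the invariant in this chamber.

**Lemma 11.** *Let $\Sigma$ be represented by a surface of genus $\gamma\ge1$. The restriction of $D^w_{X,\Sigma}$ to $\mathrm{Sym}^*(H_0\oplus\Sigma^\perp)$ is annihilated by an ideal of $\mathbb C[x,\Sigma]$ depending only on $\gamma$. The zeros of this ideal are among the points $(2,2r)$ and $(-2,2ir)$, for integers $|r|<\gamma$.*

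*Proof.* By the gluing formula [M1, proposition 4], $D^w+D^{w+\Sigma}$ is annihilated by every relation between $\mu(x)$ and $\mu(\Sigma)$ in $HF^*(\Sigma\times S^1)$. By [M1, proposition 20], their joint eigenvalues are $(2,2r)$ for odd $r$ and $(-2,2ir)$ for even $r$, with $|r|<\gamma$.

The two summands live in degrees that differ by 2 modulo 4. So $D^w$ is a linear combination of the sum and of its composite with $z\mapsto i^{\deg z}z$. Now intersect the ideal of relations with its images under the powers of $(x,\Sigma)\mapsto(-x,i\Sigma)$. ∎

We also use the full blow-up formulas of Fintushel and Stern [FS, §4], which hold for $b=1$ in the chamber of a small neck (see [G, §2.2]). Inserting $e^{tE}$ amounts to inserting $B(x,t)=e^{-xt^2/6}\sigma_3(t)$ if $w$ is unchanged, and $S(x,t)=e^{-xt^2/6}\sigma(t)$ if $w$ becomes $w+E$. These Weierstrass functions have $g_2=4(x^2/3-1)$ and $g_3=(8x^3-36x)/27$. The same formulas hold for $\Delta$, with no reference to chambers.

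**Lemma 12.** *Let $R=\mathbb C[x]/(x-2)^n$. Over $R$, the series $\bar B=e^{t^2/2}B$ and $\bar S=e^{t^2/2}S$ lie in $e^tR[t,e^{\pm2t}]$. For even $k>0$, the elements $\bar B^k$ and $\bar S^k$ generate the unit ideal of $R[t,e^{\pm2t}]$.*

*Proof.* The elliptic curve acquires a node at $x=2$. Near that point the product expansions of the Weierstrass functions give
$$\bar B=e^{ct^2}\cosh(\nu t)\prod_{j\ge1}\frac{(1+\kappa^je^{2\nu t})(1+\kappa^je^{-2\nu t})}{(1+\kappa^j)^2}.$$
The formula for $\bar S$ has $\sinh(\nu t)/\nu$, and minus signs in the product. Here $c,\kappa,\nu$ are holomorphic in $x$, with values $0,0,1$ at $x=2$ [FS, §5]. Expanding in $x-2$ gives the first claim.

Modulo the nilpotent element $x-2$, the two series are $\cosh t$ and $\sinh t$. The second claim follows from $\cosh^2t-\sinh^2t=1$. ∎

**Theorem 13.** *Let $X$ and $X'$ be closed simply connected four-manifolds with $b^+=1$ and identified intersection forms, and let $w$ be any integral class. There are finitely many characteristic classes $K_j$ and polynomials $p_j(\alpha,\lambda)$ such that, in every chamber,*
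$$D^w_{X,\omega}(e^{\alpha+\lambda x})=D^w_{X',\omega}(e^{\alpha+\lambda x})+\Gamma(\alpha,\lambda)+i^{w^2+3}\,\Gamma(i\alpha,-\lambda),$$
*where*
$$\Gamma(\alpha,\lambda)=e^{\alpha^2/2+2\lambda}\sum_jp_j(\alpha,\lambda)\,e^{K_j\cdot\alpha}.$$

*Proof.* Blow up both manifolds twice and replace $w$ by $w+E_1$. It suffices to treat this case, as the original series is recovered by differentiating along $E_1$ and restricting.

Now $h\mapsto h^2$ and $h\mapsto w\cdot h$ are independent linear forms modulo 2. Call $h\in\Lambda$ *good* if $h^2$ is positive and even and $w\cdot h$ is odd. Good classes generate the sublattice $\Lambda_{ev}$ of classes of even square. Indeed, a class killed by both forms becomes good after adding a large odd multiple of a good class.

Fix a good $h$, and blow up $k=h^2$ more times, with exceptional classes $E'_i$. The class $\Sigma=h-\sum E_i'$ has square zero. It has odd intersection with both $\tilde w=w$ and $\tilde w=w+\sum E_i'$. Represent it by surfaces of the same genus $\gamma$ in the two manifolds. Since $\Delta$ can be computed in any chamber, lemma 11 applies to the difference $\tilde\Delta^{\tilde w}$ on these blow-ups. For $\alpha\in h^\perp$ and $z\in\mathbb C[x]$,
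$$\tilde\Delta^{w}(e^{\alpha+s\Sigma}z)=\Delta^w\big(e^{\alpha+sh}B(x,s)^kz\big),\tag{10}$$
and the same holds for the other $\tilde w$, with $S$ in place of $B$.

*Finite type.* For some $n$, the left side of (10) vanishes whenever $(x^2-4)^n$ divides $z$. The series $B$ is invertible in $\mathbb C[x][[s]]$, and the classes $\alpha+sh$ fill $H$. So $(x^2-4)^n$ annihilates $\Delta^w$ on all of $\mathbb A(X)$. Write $\Delta^w=\Delta_++\Delta_-$, where $(x\mp2)^n$ annihilates $\Delta_\pm$.

*Differential equations.* Let $G(\beta)$ be the functional $z\mapsto e^{-\beta^2/2}\Delta_+(e^\beta z)$. This is a formal series in $\beta\in H$ with values in the $R$-module $R^*$. We have $(\alpha+s\Sigma)^2=\alpha^2$ and $(\alpha+sh)^2=\alpha^2+ks^2$. So (10) and lemma 11 show that both
$$\bar B(s)^k\,G(\alpha+sh)\qquad\text{and}\qquad\bar S(s)^k\,G(\alpha+sh)$$
are killed by a power of $\prod_{|r|<\gamma}(\partial_s-2r)$.

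By lemma 12, $G(\alpha+sh)$ is then a finite sum of terms $s^je^{2rs}G_{jr}(\alpha)$ with $r\in\mathbb Z$. That is, for every good $h$, the series $G$ is killed by a polynomial in $\partial_h$ whose roots are even integers.

Choose a basis of $H$ consisting of good classes. The resulting equations show that $G$ is a finite sum of polynomials times exponentials $e^{K\cdot\beta}$. Evaluating $G$ on $z=e^{\lambda x}$ shows that $\Gamma=\Delta_+(e^{\alpha+\lambda x})$ has the stated form.

*The exponents.* Each $K$ is even on good classes, hence on $\Lambda_{ev}$. The dependence of $G$ on the $E_2$ coordinate is through a factor $\bar B$, so $K\cdot E_2$ is odd. Since $\Lambda=\Lambda_{ev}+\mathbb ZE_2$, the class $K$ is integral and characteristic.

Finally, $\Delta^w$ is supported in degrees congruent to $-w^2-3$ modulo 4. Hence $\Delta_-(e^{\alpha+\lambda x})=i^{w^2+3}\Delta_+(e^{i\alpha-\lambda x})$. ∎

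## 7. Conjecture

Theorem 13 shows that, for $b^+=1$, all the smooth information in the Donaldson invariants is carried by finitely many basic classes. The work of Moore and Witten [MW] predicts which classes these are. We have not proved this prediction, which in our notation reads as follows.

**Conjecture 14.** *In theorem 13, the difference $\varepsilon_1\Delta^w(e^{\alpha+\lambda x})$ equals $\mathcal S(\alpha,\lambda)+i^{d_0}\mathcal S(-i\alpha,-\lambda)$, with $SW(g,K)$ replaced by $SW_{X,\omega}(K)-SW_{X',\omega}(K)$.*

Both sides are independent of the chamber, and both have the shape given by theorem 13. We also expect theorem 10 to extend to non-trivial bundles of four-manifolds, where the Seiberg–Witten invariants are no longer linking numbers.
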